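\documentclass[reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}
\usepackage{fullpage}

\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}^1}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\F}{\mathfrak{F}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title{On Lindenstrauss's measure rigidity theorem: \\ an effective version with a polynomial rate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Measure rigidity, diagonal actions, entropy, effective equidistribution, spectral gap}

\begin{abstract}
We prove a quantitative form of Lindenstrauss's theorem on measures of positive entropy for the diagonal action on a compact irreducible quotient of $\mathrm{PSL}_2(\R)\times\mathrm{PSL}_2(\R)$. If a measure on a horocycle has entropy $hT$ at the single scale $e^{-T}$, then its average over a square of side $T$ in the diagonal group dominates $h-\eps$ times Haar measure, with an error $O_\eps(T^{-1/5})$ on Lipschitz functions. The weight $h$ is best possible, and the exponent does not depend on $h$, on $\eps$, or on the lattice. As an application we show that, for all starting points on a horocycle outside a set of Hausdorff dimension zero, the orbit of such a square is $T^{-1/10}$-dense for all large $T$.
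\end{abstract}

\maketitle

\section{Introduction}

Let $G=G_1\times G_2$ with $G_1=G_2=\mathrm{PSL}_2(\R)$, let $\Gamma$ be an irreducible cocompact lattice in $G$, and let $m$ denote the Haar probability measure on $X=G/\Gamma$. Put
\[
a_s=\begin{pmatrix} e^{s/2}&0\\0&e^{-s/2}\end{pmatrix},\qquad a(s,t)=(a_s,a_t),\qquad u_y=\left(\begin{pmatrix}1&y\\0&1\end{pmatrix},1\right),
\]
and let $A$ be the group of all $a(s,t)$. A theorem of Lindenstrauss \cite{L} from 2006 says that $m$ is the only $A$-invariant and ergodic probability measure on $X$ for which $a(1,0)$ has positive entropy. The entropy of $m$ is $1$, so an equivalent formulation is that
\begin{equation}\label{qualitative}
\nu\ge h\, m
\end{equation}
for every $A$-invariant probability measure $\nu$ for which $a(1,0)$ has entropy $h$. The proof, by the low entropy method, works with leafwise measures and gives no rate. In this paper we solve the problem of making \eqref{qualitative} effective, that is, of proving it with an error term for measures whose entropy is known only at a finite scale.

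\smallskip

On the circle, the corresponding problem was solved by Bourgain, Lindenstrauss, Michel and Venkatesh \cite{BLMV}, who made the theorem of Rudolph \cite{R} and Johnson \cite{J} effective. If a measure $\nu$ on $\R/\Z$ has entropy at least $hT$ at the scale $e^{-T}$, and $f\ge0$ is smooth, they find $n=2^i3^j\le e^T$ with
\begin{equation}\label{circle}
\int f(nx)\,\dd\nu(x)\ge (h-\eps)\int_0^1 f(x)\,\dd x-O_f\big(T^{-c\eps}\big).
\end{equation}
Z.~Wang \cite{W} extended this work to actions on tori. On quotients of semisimple groups, polynomial rates are now available for unipotent flows \cite{LMW, LMY}. For diagonal flows, the spectral gap gives effective statements when the entropy is close to maximal; see Ellenberg, Michel and Venkatesh \cite{EMV}, Khayutin \cite{Kh}, and Kim and Mor \cite{KM}. We know of no earlier rate in \eqref{qualitative} for small $h$.

\smallskip

To state the results we need entropy at a finite scale. Fix a bounded Borel fundamental domain $\F\subset G$, and let $b(x)\in\F$ represent $x\in X$. Define $U_s(x)\in\Gamma$ by
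\begin{equation}\label{defU}
a(s,0)\,b(x)\,U_s(x)=b\big(a(s,0)x\big).
\end{equation}
For a probability measure $\nu$ on $X$, let $H_T(\nu)$ be the Shannon entropy of the random variable $U_T$. Our hypothesis is that
\begin{equation}\label{hyp}
H_T\big(a(0,t)\nu\big)\ge hT\qquad\text{for } 0\le t\le T,
\end{equation}
and our conclusions concern the measure
\[
\mu_T=\frac1{T^2}\int_0^T\!\!\int_0^T a(s,t)\nu\;\dd s\,\dd t .
\]
There are two basic examples. If $\nu$ is $A$-invariant, then $\mu_T=\nu$ and \eqref{hyp} just says that $H_T(\nu)\ge hT$. If $\nu$ is the image of an arbitrary probability measure $\sigma$ on $[0,1]$ under $y\mapsto u_yx_0$, then \eqref{hyp} says, up to $O(1)$, that $\sigma$ has entropy at least $hT$ for the partition into intervals of length $e^{-T}$; see Lemma \ref{coding}.

\smallskip

Let $d$ be the right-invariant Riemannian distance on $G_i$ that comes from the Hilbert--Schmidt norm on the Lie algebra. We give $G$ the product metric and $X$ the quotient metric.

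\begin{theorem}\label{main}
For every $\eps>0$ there are constants $C$ and $T_0$, depending only on $\eps$ and $\F$, with the following property. Let $T\ge T_0$ and let $\nu$ satisfy \eqref{hyp}. Let $L\ge2$, and let $f:X\to[0,1]$ satisfy
\[
\big|f\big((g_1,g_2)x\big)-f(x)\big|\le L\,d(g_1,1)+d(g_2,1)
\]
for all $(g_1,g_2)\in G$ and $x\in X$. Then
\begin{equation}\label{main_ineq}
\int f\,\dd\mu_T\ \ge\ (h-\eps)\int f\,\dd m-C\Big(\frac{\log L}{T}\Big)^{1/5}.
\end{equation}
\end{theorem}

\noindent{\sc Remarks.}

(i) The level sets of $U_T$ are comparable with Bowen balls, so for invariant $\nu$ the ratio $H_T(\nu)/T$ tends to the entropy of $a(1,0)$. Letting $T\to\infty$ in \eqref{main_ineq} therefore recovers \eqref{qualitative}, which is not used in the proof.

\smallskip

(ii) The weight $h$ cannot be increased. This is shown by $\nu=hm+(1-h)\nu_0$, where $\nu_0$ is the invariant probability measure on a compact $A$-orbit.

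\smallskip

(iii) Unlike the exponent in \eqref{circle}, the exponent in \eqref{main_ineq} does not shrink with $\eps$. The inequality also remains non-trivial for $L=e^{cT}$ with $c$ small. In the directions of $G_1$ it thus reaches a fixed power of the scale $e^{-T}$ at which the hypothesis is made.

\smallskip

The same argument gives a lower bound on every small ball, with no additive error. Fix $r_0>0$ smaller than the injectivity radius of $X$.

\begin{theorem}\label{balls}
Let $\eps>0$, let $T\ge T_0(\eps,\F)$, and let $\nu$ satisfy \eqref{hyp}. Then
\[
\mu_T(B)\ge (h-\eps)\,m(B)
\]
for every ball $B\subset X$ whose radius lies between $T^{-1/9}\log T$ and $r_0$.
\end{theorem}

From Theorem \ref{balls} we deduce an effective density statement for individual orbits.

\begin{theorem}\label{density}
Let $x_0\in X$, and let $E_T$ be the set of $y\in[0,1]$ for which $\{a(s,t)u_yx_0: 0\le s,t\le T\}$ is not $T^{-1/10}$-dense in $X$. For $\eps>0$ and $T\ge T_0(\eps,\Gamma)$, the set $E_T$ can be covered by $e^{\eps T}$ intervals of length $e^{-T}$. The set of $y$ that belong to $E_T$ for arbitrarily large $T$ has Hausdorff dimension zero.
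\end{theorem}

\noindent{\sc Remark.} A power of $T$ is the true scale in Theorems \ref{balls} and \ref{density}. The $r$-neighbourhood of the orbit of a square has measure $O(T^2r^4)$, which is less than $1/2$ if $r=cT^{-1/2}$ with $c$ small. By Fubini's theorem, some ball of this radius is missed by the orbits of half of all $y\in[0,1]$. Normalized Lebesgue measure on these $y$ satisfies \eqref{hyp} with $h=1-O(1/T)$. We do not claim that our exponents are optimal, and we have not computed how the constants depend on $\eps$.

\smallskip

The proof has three steps. First, pigeonholing the entropy gives a scale proportional to $T$ at which the itinerary in the direction of $G_1$ is almost independent of the position in the direction of $G_2$. This is a finite substitute for the product structure of Einsiedler and Katok \cite{EK}. Second, these itineraries act on the boundary of $G_2$ as an expander, by the method of Bourgain and Gamburd \cite{BG}, which was adapted to non-compact groups in \cite{BY, BISG}. This turns positive entropy in one direction into almost maximal entropy in the other. A transfer of this kind is also the basis of Host's proof \cite{Host} of Rudolph's theorem and of \cite{BLMV}. Third, a large deviation estimate converts almost maximal entropy into equidistribution, as in \cite{EMV, Kh}. That estimate requires no regularity in the directions of $G_1$, and this is why a fixed loss of entropy still yields a rate.

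\section{Preliminary lemmas}

For $g\in G_i$, let $|g|$ be the distance by which $g$ moves the point $\sqrt{-1}$ of the hyperbolic plane. Thus $|a_s|=|s|$, and $K_i=\{g\in G_i:|g|=0\}$ is a maximal compact subgroup. We write $g=(g_1,g_2)$ for elements of $G$. Let $B_i(r)$ be the open $d$-ball of radius $r$ about $1$ in $G_i$, and put $B(r,\rho)=B_1(r)\times B_2(\rho)$. Implied constants may depend on $\Gamma$ and $\F$. The parameters $\eps$ and $\alpha$ lie in $(0,1)$, and ``large'' means large in terms of the fixed parameters.

\subsection{Three properties of the lattice}

By the arithmeticity theorem of Margulis, $\Gamma$ is commensurable, up to conjugation, with the group of norm one units of an order in a quaternion division algebra over a totally real field; see \cite[\S1]{KS}. For $\gamma\in\Gamma\setminus\{1\}$, the number $\tr^2\gamma_2-4$ is therefore a non-zero algebraic integer of that field. Its images under the other embeddings are $\tr^2\gamma_1-4$ and numbers in $[-4,0]$. Its norm is at least $1$ in absolute value, so
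\begin{equation}\label{liouville}
\big|\tr^2\gamma_2-4\big|\gg e^{-|\gamma_1|}\qquad(\gamma\ne1).
\end{equation}

Next, $\Gamma$ has the rapid decay property, by a theorem of Chatterji \cite{Ch}. Let $\lambda_\Gamma$ denote the regular representation. If $\ell\ge2$ and $p$ is a function on $\Gamma$ supported where $|\gamma_1|+|\gamma_2|\le\ell$, then
\begin{equation}\label{RD}
\|\lambda_\Gamma(p)\|\ll \ell^{O(1)}\,\|p\|_2 .
\end{equation}

Finally, $X$ has a strong spectral gap; see Kelmer and Sarnak \cite[Theorem 2]{KS}. Together with \cite{CHH}, this gives a number $\kappa_0\in(0,1)$ such that
\begin{equation}\label{gap}
|\langle \phi\circ g,\psi\rangle|\ll e^{-\kappa_0|g|}\,\|\phi\|_2\,\|\psi\|_2
\end{equation}
whenever $g\in G_i$ and $\phi,\psi\in L^2(X)$ have mean zero and transform by characters of $K_i$. Expanding in Fourier series along $K_1$, we deduce that
\begin{equation}\label{mixing}
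\Big|\langle \phi\circ a(s,0),\phi\rangle-\Big(\int\phi\,\dd m\Big)^2\Big|\ll L^2e^{-\kappa_0|s|}
\end{equation}
for every $\phi:X\to[0,1]$ with Lipschitz constant at most $L$, where $L\ge2$.

\subsection{Coding of orbits}

The group $G_2$ acts on the right on the projective line $\PP\cong\R/\pi\Z$ of row vectors. Let $\xi(x)\in\PP$ be the direction of the first row of $b(x)_2$. From \eqref{defU} we have
\begin{equation}\label{cocycle}
U_{s+s'}(x)=U_s(x)\,U_{s'}\big(a(s,0)x\big),\qquad \xi\big(a(s,0)x\big)=\xi(x)\,U_s(x)_2 .
\end{equation}
Since $\F$ is bounded, there is a constant $A_0$ such that, for $0\le s\le\ell$, the map $U_s$ takes its values in
\[
\Gamma(\ell)=\{\gamma\in\Gamma:\ |\gamma_1|\le \ell+A_0,\ \ |\gamma_2|\le A_0\}.
\]
A volume comparison gives $\#\Gamma(\ell)\ll e^\ell$. In particular $h\le 1+O(1/T)$ in \eqref{hyp}.

\begin{lemma}\label{coding}
Let $\sigma$ be a probability measure on $[0,1]$, and let $\nu$ be its image under $y\mapsto u_yx_0$. For every $t$, the entropy $H_T(a(0,t)\nu)$ differs by $O(1)$ from the entropy of $\sigma$ for the partition into intervals of length $e^{-T}$. This is uniform in $x_0$, $t$ and $T\ge 0$.
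\end{lemma}

\begin{proof}
As $a(0,t)$ commutes with $u_y$, we may take $t=0$. We have $b(u_yx_0)=u_yb(x_0)\beta_y$, with $\beta_y$ in a fixed finite subset of $\Gamma$. Put $\gamma_y=\beta_yU_T(u_yx_0)$ and $f_y=a(T,0)u_yb(x_0)\gamma_y\in\F$. Then
\[
f_y=u_{e^T(y-y')}\,f_{y'}\,\gamma_{y'}^{-1}\gamma_y .
\]
If $\gamma_y=\gamma_{y'}$, this forces $|y-y'|\ll e^{-T}$. If $|y-y'|\le e^{-T}$, it confines $\gamma_{y'}^{-1}\gamma_y$ to a fixed finite set. So the interval containing $y$ and the element $U_T(u_yx_0)$ determine each other up to $O(1)$ choices.
\end{proof}

\subsection{Expansion on the projective line}

We quote the flattening lemma of Boutonnet, Ioana and Salehi Golsefidy \cite[Lemma 4.1]{BISG}, which extends that of Benoist and de Saxc\'e \cite{BdS} to non-compact groups. We need it only for measures supported in a fixed compact set. Distances in this lemma are measured by the Hilbert--Schmidt norm in the adjoint representation, and on compact sets they are comparable with $d$. We write $P_\delta$ for the uniform probability density on the $\delta$-ball about $1$, and $Q^{(\rho)}$ for the $\rho$-neighbourhood of a set $Q$.

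\begin{lemma}[Flattening]\label{flat}
For all $\alpha,\kappa>0$ there is $\omega>0$ such that the following holds for every compact set $\Omega\subset G_2$ and all sufficiently small $\delta$. Let $\mu$ be a symmetric probability measure on $\Omega$ with $\|\mu*P_\delta\|_2\ge\delta^{-\alpha}$. Suppose that
\[
(\mu*\mu)\big(Q^{(\rho)}\big)\le\delta^{-\omega}\rho^\kappa
\]
for all $\rho\ge\delta$ and all proper closed connected subgroups $Q$ of $G_2$. Then $\|\mu*\mu*P_\delta\|_2\le\delta^\omega\|\mu*P_\delta\|_2$.
\end{lemma}

We deduce that every sufficiently spread out measure on $\Gamma(\ell)$ expands the small subsets of $\PP$. Here $|S|$ denotes the length of $S\subset\PP$.

\begin{lemma}\label{expansion}
For all $\eps$ and $\alpha$ there are an integer $M\ge1$ and a number $\beta>0$ such that the following holds for large $\ell$, with $\delta=e^{-M\ell}$. Let $p:\Gamma(\ell)\to[0,e^{-\eps\ell}]$ have sum at most $1$. Let $S\subset\PP$ be a union of arcs of length at least $\delta$, with $|S|\le\delta^\alpha$. Then
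\[
\sum_\gamma p(\gamma)\,\big|S\cap S\gamma_2^{-1}\big|\le\delta^\beta\,|S| .
\]
\end{lemma}

\begin{proof}
Let $\omega$ be given by Lemma \ref{flat} for the parameters $\alpha/4$ and $\kappa=\eps/51$. Put
\[
M=\lceil 1/\omega\rceil,\qquad n_0=2^{\lceil2/\omega\rceil+1}M,\qquad \beta=\min\Big\{\frac{\eps}{2M},\frac{\alpha}{10n_0}\Big\}.
\]
In this proof implied constants may depend on $n_0$. If $\sum p\le e^{-\eps\ell/2}$ there is nothing to prove. Otherwise we normalize $p$, which only increases the left-hand side. So we may assume that $p$ is a probability measure with $p\le e^{-\eps\ell/2}$.

Let $q=\check p*p$, where $\check p(\gamma)=p(\gamma^{-1})$. By \eqref{RD}, we have $\|\lambda_\Gamma(q)\|\le e^{-\eps\ell/3}$. If $\Lambda$ is an abelian subgroup of $\Gamma$, then $\ell^2(\Gamma/\Lambda)$ is weakly contained in the regular representation, because $\Lambda$ is amenable. It follows that
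\begin{equation}\label{kesten}
q^{*j}(\gamma\Lambda)\le e^{-\eps j\ell/3}\qquad(\gamma\in\Gamma,\ j\ge1).
\end{equation}
We also regard $q^{*n}$ as a measure on $G_2$, by projection. For $n\le n_0$ these measures are supported in a compact set that does not depend on $\ell$.

\subsubsection{Escape from subgroups}
We claim that
\begin{equation}\label{escape}
q^{*n}\big(Q^{(\rho)}\big)\le e^{\ell}\rho^\kappa\le\delta^{-\omega}\rho^\kappa
\end{equation}
for $M\le n\le n_0$, for $\rho\ge\delta$, and for every proper closed connected subgroup $Q$ of $G_2$. This is trivial if $\rho>e^{-17\ell}$. Otherwise let $j=\lfloor \log(1/\rho)/(17\ell)\rfloor$, so that $1\le j\le M$. Fix $g\in G_2$ in the support of $q^{*(n-j)}$, and let $F$ be the set of $\gamma\in\Gamma$ in the support of $q^{*j}$ with $g\gamma_2\in Q^{(\rho)}$.

Each $\zeta\in F^{-1}F$ satisfies $|\zeta_1|\le4j\ell+O(1)$, while $\zeta_2$ is bounded and lies within $O(\rho)$ of $Q$. The elements of $Q$ have a common eigenvector in $\C^2$, so their commutators have trace $2$. Hence the commutator $\gamma$ of two elements of $F^{-1}F$ satisfies
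\[
|\gamma_1|\le16j\ell+O(1),\qquad \big|\tr^2\gamma_2-4\big|\ll\rho\le e^{-17j\ell}.
\]
By \eqref{liouville}, this forces $\gamma=1$ when $\ell$ is large. So $F$ lies in a coset of an abelian subgroup, and \eqref{kesten} gives $q^{*j}(F)\le e^{-\eps j\ell/3}\le e^\ell\rho^\kappa$. Averaging over $g$ proves \eqref{escape}.

\subsubsection{Flattening}
Trivially $\|q^{*M}*P_\delta\|_2\ll\delta^{-3/2}$. Apply Lemma \ref{flat} successively to $q^{*M},q^{*2M},q^{*4M},\dots$, using \eqref{escape}. Each doubling gains a factor $\delta^\omega$, as long as the norm is at least $\delta^{-\alpha/4}$. After at most $\lceil2/\omega\rceil$ doublings we reach some $n\le n_0$ with
\begin{equation}\label{flattened}
\|q^{*n}*P_\delta\|_2\le\delta^{-\alpha/4}.
\end{equation}

\subsubsection{Conclusion}
Let $\pi$ be the unitary quasi-regular representation of $G_2$ on $L^2(\PP)$. For bounded $g$ we have $\langle\pi(g)1_S,1_S\rangle\asymp|S\cap Sg^{-1}|$. Let $S^+$ be the union of the translates of $S$ by the support of $P_\delta$, so that $|S^+|\ll|S|$. The function $w(g)=|S\cap S^+g^{-1}|$ is at most $|S|$, and its integral over a fixed compact set is $O(|S|^2)$. By the Cauchy--Schwarz inequality and \eqref{flattened},
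\[
\langle\pi(q)^n1_S,1_S\rangle\ll\int_{G_2}(q^{*n}*P_\delta)(g)\,w(g)\,\dd g\ll\delta^{-\alpha/4}|S|^{3/2}\le\delta^{\alpha/4}|S| .
\]
The operator $\pi(q)=\pi(p)^*\pi(p)$ is positive, so Jensen's inequality for its spectral measure gives
\[
\bigg(\frac{\langle\pi(p)1_S,1_S\rangle}{|S|}\bigg)^{2n}\le\bigg(\frac{\langle\pi(q)1_S,1_S\rangle}{|S|}\bigg)^{n}\le\frac{\langle\pi(q)^n1_S,1_S\rangle}{|S|}\ll\delta^{\alpha/4}.
\]
Since $\beta<\alpha/(8n)$, the lemma follows.
\end{proof}

\subsection{From positive entropy to almost maximal entropy}

For a random variable $W$ with finitely many values, let $\iota(W)$ be its information function. It equals $-\log\Prob(W=w)$ on the event $W=w$, and $H(W)=\E\,\iota(W)$. We write $I(\cdot\,;\cdot)$ for mutual information. We will use the following consequence of Fano's inequality. If two distributions on a set of $n$ points are within total variation distance $\tau$, then their entropies differ by at most $\tau\log n+\log2$.

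Divide $\PP$ into $\lceil e^k\rceil$ equal arcs, and let $V_k(x)$ be the arc that contains $\xi(x)$.

\begin{lemma}\label{entropy}
For all $\eps$ and $\alpha$ there is $c_1>0$ such that the following holds for large $T$. Suppose that $H_T(\nu)\ge hT$. Let $z=a(s,0)x$, where $x$ has law $\nu$ and $s$ is independent of $x$ and uniform on $[0,T]$. Then there is $k\in[c_1T,\eps T]$ such that
\[
\Prob\Big(\iota\big(V_k(z)\big)>(1-\alpha)k\Big)\ge h-2\eps .
\]
\end{lemma}

\begin{proof}
Let $M$ and $\beta$ be given by Lemma \ref{expansion} for $\eps$ and $\alpha/2$. Take $\eta>0$ sufficiently small in terms of $\eps$, with $\sqrt\eta\le\min\{\alpha,\beta\}/4$. Put
\[
\tau=\eta/M,\qquad N=\lceil M/\eta\rceil,\qquad J=\lceil2/\eta\rceil,\qquad c_1=\tau N^{-J}.
\]

\subsubsection{Choice of scale}
For $0\le j\le J$, let $\ell_j=\tau TN^{-j}$ and $e_j=H(U_{\ell_j}(z))/\ell_j$. These ratios lie in $[0,2]$, so $e_j-e_{j-1}\le\eta$ for some $j\ge1$. Fix such a $j$, and set $\ell=\ell_j$ and $k=M\ell$. Then $c_1T\le k\le\eps T$. Write
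\[
U=U_\ell(z),\qquad V=V_k(z),\qquad V'=V_k\big(a(\ell,0)z\big).
\]
The choice of $j$ means that
\begin{equation}\label{stable}
H\big(U_{N\ell}(z)\big)\ge N\big(H(U)-\eta\ell\big).
\end{equation}

Given $s_0\in[0,\ell)$, cut $[0,T]$ at the points $s_0+i\ell$. By \eqref{cocycle}, the element $U_T(x)$ is determined by the elements $U_\ell(a(s_0+i\ell,0)x)$ with $0\le s_0+i\ell<T$, together with two end pieces that lie in $\Gamma(\ell)$. Taking entropies and integrating over $s_0$ gives
\[
\ell hT\le\int_0^TH\big(U_\ell(a(s,0)x)\big)\,\dd s+3\ell^2 .
\]
Entropy is concave, so $H(U)\ge(h-3\tau)\ell$. As $U$ takes $O(e^\ell)$ values, we also have $\E\max\{\iota(U)-\ell,0\}\ll1$. Therefore
\begin{equation}\label{positive}
\Prob\big(\iota(U)\ge\eps\ell\big)\ge h-\eps-4\tau .
\end{equation}

\subsubsection{Almost independence}
For $0\le i\le N$, let $z_i=a(i\ell,0)z$, and put $U^{(i)}=U_\ell(z_i)$ and $V^{(i)}=V_k(z_i)$. The second component of $U^{(i)}$ is bounded. By \eqref{cocycle}, once $U^{(i)}$ is known, the arcs $V^{(i)}$ and $V^{(i+1)}$ determine each other up to $O(1)$ choices. The law of $z_i$ is within total variation distance $N\ell/T\le\tau$ of the law of $z$. Hence the chain rule and Fano's inequality give
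\[
H\big(U_{N\ell}(z)\big)\le H(V^{(0)})+\sum_{i=0}^{N-1}\Big(H\big(U^{(i)}\mid V^{(i)}\big)+O(1)\Big)\le k+N\Big(H(U\mid V)+O(\tau k+1)\Big).
\]
We have $k/N\le\eta\ell$ and $\tau k=\eta\ell$, so comparison with \eqref{stable} shows that $I(U;V)\ll\eta\ell$. Moreover $H(V')\le H(V)+O(\eta\ell)$ and $H(U,V')=H(U,V)+O(1)$. Thus $I(U;V')\ll\eta\ell$ as well.

Put $D=\iota(U)+\iota(V)-\iota(U,V)$. Then $\E D=I(U;V)$ and $\E e^{-D}\le1$, which implies $\E|D|\ll\eta\ell$. The same bound holds with $V'$ in place of $V$. Both $\iota(U,V)$ and $\iota(U,V')$ are at most $\iota(U,V,V')$, and they differ from it by $O(1)$ in expectation. It follows that $\E|\iota(V)-\iota(V')|\ll\eta\ell$. By Markov's inequality, outside an event of probability $O(\sqrt\eta)$ we have
\begin{equation}\label{typical}
D\le\sqrt\eta\,\ell\qquad\text{and}\qquad\iota(V')\le\iota(V)+\sqrt\eta\,\ell .
\end{equation}

\subsubsection{Conclusion}
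Let $\delta=e^{-k}$. For an integer $n$ with $0\le n\le(1-\alpha)k$, let $\mathcal E_n$ be the event that \eqref{typical} holds, that $\iota(U)\ge\eps\ell$, and that $n\le\iota(V)<n+1$. On this event, $V$ and $V'$ take only $O(e^{n+\sqrt\eta\ell})$ values. Let $S$ be the union of these arcs, each enlarged by a sufficiently large constant multiple of $\delta$. Then
\[
|S|\ll e^{n+\sqrt\eta\ell}\delta ,
\]
and in particular $|S|\le\delta^{\alpha/2}$. Put $p(\gamma)=\Prob(U=\gamma)$ when this probability is at most $e^{-\eps\ell}$, and put $p(\gamma)=0$ otherwise.

Let $(\gamma,v)$ be a value taken by $(U,V)$ on $\mathcal E_n$. By \eqref{cocycle}, the whole arc $v$ lies in $S\cap S\gamma_2^{-1}$. By \eqref{typical}, we have $\Prob(U=\gamma,V=v)\le e^{\sqrt\eta\ell-n}p(\gamma)$. Lemma \ref{expansion} now gives
\[
\Prob(\mathcal E_n)\le e^{\sqrt\eta\ell-n}\,\delta^{-1}\sum_\gamma p(\gamma)\,\big|S\cap S\gamma_2^{-1}\big|\ll e^{2\sqrt\eta\ell}\delta^\beta\le\delta^{\beta/2}.
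\]
Summing over $n$, we find that the event that both $\iota(U)\ge\eps\ell$ and $\iota(V)\le(1-\alpha)k$ has probability $O(\sqrt\eta+ke^{-\beta k/2})$. Together with \eqref{positive}, this proves the lemma.
\end{proof}

\subsection{Large deviations}

The next lemma is a continuous version of the standard bound for the time that a walk on an expander spends in a small set.

\begin{lemma}\label{deviations}
For every $\eps$ there are $\theta_0,c_0>0$ such that the following holds for large $k$. If $Y\subset X$ is a Borel set with $m(B_2(1)Y)\le\theta_0$, then
\[
m\Big\{x\in X:\ \int_0^k1_Y\big(a(0,t)x\big)\,\dd t\ge\eps k\Big\}\le e^{-c_0k}.
\]
\end{lemma}

\begin{proof}
All group elements in this proof lie in $G_2$. Let $D_r=\{g:|g|\le r\}$ and $W=D_2Y$. Finitely many left translates of $B_2(1)$ cover $D_2$, so $m(W)\ll\theta_0$. Let $\mathcal A_r\phi(x)$ be the average of $\phi(gx)$ over $g\in D_r$. The set $D_r$ is bi-$K_2$-invariant, so by \eqref{gap} the operator $\mathcal A_r$ has norm $O(e^{-\kappa_0r})$ on functions of mean zero. Hence
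\begin{equation}\label{restricted}
\|1_W\mathcal A_r1_W\|\ll\theta_0+e^{-\kappa_0r}.
\end{equation}

Let $R\ge2$ be an integer. Let $n\ge1$, and let $t_0<t_1<\dots<t_n$ have gaps at least $R$. Let $Z$ be the set of $x$ such that $a_{t_i}x\in D_1Y$ for every $i$. We claim that
\begin{equation}\label{multi}
m(Z)\le\Big(A_1\big(\theta_0+e^{-\kappa_0R}\big)\Big)^n
\end{equation}
for a constant $A_1$ that depends only on $\Gamma$. By the invariance of $m$ we may assume that $t_0=0$. Put $r_i=t_i-t_{i-1}+2$. For $x\in X$, let $v(x)$ be the Haar measure of the set of $(g_1,\dots,g_n)\in G_2^n$ such that, with $g_0=1$,
\[
g_ix\in W\quad(0\le i\le n),\qquad |g_ig_{i-1}^{-1}|\le r_i\quad(1\le i\le n).
\]
Since $\operatorname{vol}D_r\ll e^r$, it follows from \eqref{restricted} that
\begin{equation}\label{upper}
\int v\,\dd m\le\prod_{i=1}^n\operatorname{vol}(D_{r_i})\,\|1_W\mathcal A_{r_i}1_W\|\le e^{t_n+O(n)}\big(\theta_0+e^{-\kappa_0R}\big)^n.
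\end{equation}
For a lower bound, write $g_n=\vartheta'a_r\vartheta$ in polar coordinates, with $\vartheta,\vartheta'\in K_2$. Suppose that $\vartheta x\in Z$ and $t_n\le r\le t_n+1$. Then every choice of $g_i\in D_1a_{t_i}\vartheta$, for $0<i<n$, is counted by $v(x)$. Haar measure is proportional to $\sinh r\,\dd r\,\dd\vartheta\,\dd\vartheta'$, so
\[
v(x)\ge e^{t_n-O(n)}\int_{K_2}1_Z(\vartheta x)\,\dd\vartheta .
\]
Integrating over $x$ and comparing with \eqref{upper} proves \eqref{multi}.

Now let $x$ belong to the set in the lemma. Some progression $t+R\Z$ contains at least $\eps k/R$ times in $[0,k]$ at which the orbit of $x$ lies in $Y$. Round these times down to integers. We obtain a sequence as above, with $n=\lceil\eps k/R\rceil-1$, which lies in one residue class modulo $R$ and for which $x\in Z$. There are at most $R\,2^{k/R+1}$ such sequences. Choose $R$ and $\theta_0$ so that $A_1(\theta_0+e^{-\kappa_0R})\le4^{-1/\eps}$. The total measure is then $O_\eps(2^{-k/R})$, and we may take $c_0=1/(2R)$.
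\end{proof}

\section{Proof of Theorem \ref{main}}

Since $\eps$ is arbitrary, it is enough to prove each statement below with $O(\eps)$ in place of $\eps$.

\subsection{Sets with a small neighbourhood}

We first combine Lemmas \ref{entropy} and \ref{deviations}.

\begin{lemma}\label{small}
For every $\eps$ there are $\theta>0$ and $c\in(0,\eps)$ such that the following holds for large $T$. If $\nu$ satisfies \eqref{hyp}, and $Y\subset X$ is a Borel set with $m\big(B(e^{-cT},1)Y\big)\le\theta$, then
\[
\mu_T(X\setminus Y)\ge h-\eps .
\]
\end{lemma}

\begin{proof}
Take $\theta_0$ and $c_0$ from Lemma \ref{deviations}, and put $\alpha=c_0/3$. Take $c_1$ from Lemma \ref{entropy}, and let $c=\alpha c_1/3$. Put $Y^+=B(e^{-cT},1)Y$. Finitely many left translates of $B_2(1)$ cover $B_2(2)$, so $m(B_2(1)Y^+)\le\theta_0$ if $\theta$ is a small enough multiple of $\theta_0$.

Let $z$ and $k$ be as in Lemma \ref{entropy}. Let $Z$ be the set of $x$ such that $a(0,t)x\in Y$ for a set of $t\in[0,k]$ of measure at least $\eps k$. Define $Z^+$ in the same way from $Y^+$. Lemma \ref{deviations} gives $m(Z^+)\le e^{-3\alpha k}$. Consider the box
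\[
\mathcal B=B_1(e^{-cT})\times\big\{g\in G_2:\ a_tga_{-t}\in B_2(1)\text{ for }0\le t\le k\big\}.
\]
It satisfies $\mathcal BZ\subset Z^+$, and its Haar measure is $\gg e^{-3cT-k}\ge e^{-(1+\alpha)k}$.

Let $\mathcal V$ be the set of arcs $V_k(x)$ with $x\in Z$. For each $v\in\mathcal V$, choose $x_v\in Z$ with $V_k(x_v)=v$. If $g\in\mathcal B$, then $g_2$ is bounded and its upper right entry is $O(e^{-k})$. So the direction of the first row of $g_2b(x_v)_2$ lies within $O(e^{-k})$ of $v$. The sets $\mathcal Bb(x_v)$ therefore have bounded overlap. They lie in a fixed bounded subset of $G$, on which the projection to $X$ has bounded multiplicity. Hence
\[
\#\mathcal V\ll e^{(1+\alpha)k}\,m(Z^+)\le e^{(1-2\alpha)k}.
\]
Consequently the event that both $z\in Z$ and $\iota(V_k(z))>(1-\alpha)k$ has probability $O(e^{-\alpha k})$. Lemma \ref{entropy} now shows that $\Prob(z\notin Z)\ge h-3\eps$. By the definition of $Z$,
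\begin{equation}\label{strip}
\frac1{Tk}\int_0^k\!\!\int_0^T\big(a(s,t)\nu\big)(X\setminus Y)\,\dd s\,\dd t\ge h-O(\eps).
\end{equation}

By \eqref{hyp}, the same argument applies to $a(0,t_0)\nu$ for every $t_0\in[0,T]$, with a width $k\in[c_1T,\eps T]$ that may depend on $t_0$. Starting from $t_0=0$, we stack these strips until they fill the square $[0,T]^2$ up to a strip of width at most $\eps T$. Adding the corresponding inequalities \eqref{strip}, weighted by the widths, proves the lemma.
\end{proof}

\subsection{Minorants}

We apply Lemma \ref{small} to the set of points at which an ergodic average is too small. With $c$ as in that lemma, put
\[
\mathcal M\phi(x)=\frac2{cT}\int_0^{cT/2}\phi\big(a(s,0)x\big)\,\dd s .
\]

\begin{lemma}\label{minorant}
Let $T$ be large and let $\nu$ satisfy \eqref{hyp}. Let $0<\rho\le1$ and $L\ge2$. Let $f:X\to[0,1]$ be a Borel function, and let $\phi:X\to[0,1]$ be a non-zero function with Lipschitz constant at most $L$. Suppose that
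\[
f(gx)\ge\phi(x)\qquad\text{for all } x\in X \text{ and } g\in B(e^{-cT/2},\rho).
\]
Then
\begin{equation}\label{transfer}
\int f\,\dd\mu_T\ge(h-2\eps)\int\phi\,\dd m-O_\eps\Bigg(\frac{\|\phi\|_2}{\rho^{3/2}}\bigg(\frac{\log(L/\|\phi\|_2)}{T}\bigg)^{1/2}\Bigg).
\end{equation}
\end{lemma}

\begin{proof}
Let $\varsigma^2$ be the variance of $\mathcal M\phi$ with respect to $m$. By \eqref{mixing} and the trivial bound for correlations,
\[
\varsigma^2\ll\frac1{cT}\int_0^\infty\min\big\{\|\phi\|_2^2,\,L^2e^{-\kappa_0s}\big\}\,\dd s\ll_\eps\frac{\|\phi\|_2^2\,\log(L/\|\phi\|_2)}{T}.
\]
For $\lambda>0$, let $Y$ be the set of $x$ with $\mathcal Mf(x)<\int\phi\,\dd m-\lambda$. Conjugation by $a_s$ multiplies distances by at most $e^{|s|}$. The hypothesis therefore gives $\mathcal M\phi(gx)\le\mathcal Mf(x)$ for all $g\in B(e^{-cT},\rho)$. By Chebyshev's inequality,
\[
m\big(B(e^{-cT},\rho)Y\big)\le\varsigma^2/\lambda^2 .
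\]
The ball $B_2(1)$ is covered by $O(\rho^{-3})$ left translates of $B_2(\rho)$. So Lemma \ref{small} applies to $Y$ if we take $\lambda$ to be the error term in \eqref{transfer}, with a sufficiently large constant.

It follows that $a(s,t)x\notin Y$ with probability at least $h-\eps$, when $x$ has law $\nu$ and $(s,t)$ is uniform in $[0,T]^2$. Discarding the values $s>T-cT/2$ costs at most $\eps$ in probability. Since $f\ge0$ and $h-2\eps\le1$, we conclude that
\[
\int f\,\dd\mu_T\ge\frac1{T^2}\int_0^T\!\!\int_0^{T-cT/2}\!\!\int_X\mathcal Mf\big(a(s,t)x\big)\,\dd\nu(x)\,\dd s\,\dd t\ge(h-2\eps)\int\phi\,\dd m-\lambda .\qedhere
\]
\end{proof}

\subsection{Choosing the minorant}

Let $f$ be as in Theorem \ref{main}, and put $\rho=(T^{-1}\log L)^{1/5}$. If $\log L\ge cT/4$, then \eqref{main_ineq} is trivial for large $C$. Otherwise $Le^{-cT/2}\le e^{-cT/4}\le\rho\le1$, and we take
\[
\phi=\max\{f-2\rho,\,0\}.
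\]
If $\phi=0$, then \eqref{main_ineq} is again trivial. If not, Lemma \ref{minorant} applies with Lipschitz constant $2L$. We have $\int\phi\,\dd m\ge\int f\,\dd m-2\rho$, and $\|\phi\|_2^2\log(2L/\|\phi\|_2)\ll\log L$. The error term in \eqref{transfer} is therefore $O_\eps(\rho^{-3/2}\rho^{5/2})=O_\eps(\rho)$. This proves Theorem \ref{main}.

\section{Proofs of Theorems \ref{balls} and \ref{density}}

\subsection{Small balls}

We may assume that $\eps$ is small. Let $B$ have radius $r$, and let $f=1_B$. Choose $\phi:X\to[0,1]$, with Lipschitz constant $1/(\eps r)$, that equals $1$ on the concentric ball of radius $(1-2\eps)r$ and vanishes outside the concentric ball of radius $(1-\eps)r$. Since $X$ has dimension $6$,
\[
m(B)\asymp r^6,\qquad\int\phi\,\dd m\ge\big(1-O(\eps)\big)\,m(B),\qquad\|\phi\|_2\asymp r^3 .
\]
For large $T$, Lemma \ref{minorant} applies with $\rho=\eps r/2$. The error term in \eqref{transfer} is
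\[
O_\eps\Big(r^{3/2}\big(T^{-1}\log T\big)^{1/2}\Big)=O_\eps\big(r^6(\log T)^{-4}\big),
\]
because $r\ge T^{-1/9}\log T$. Hence $\mu_T(B)\ge(h-O(\eps))\,m(B)$, which proves Theorem \ref{balls}.

\subsection{Density of orbits}

Let $E_T'\supset E_T$ be the set of $y$ whose orbit is not $\frac12T^{-1/10}$-dense. Cover $X$ by $O(T)$ balls of radius $T^{-1/9}\log T$. For large $T$, the orbit of each $y\in E_T'$ misses one of these balls.

Fix one such ball $B$, and divide $[0,1]$ into intervals of length $e^{-T}$. Suppose that more than $e^{\eps T/2}$ of the intervals contain a point whose orbit misses $B$. Choose one such point in each of them, and let $\sigma$ be the uniform measure on the chosen points. By Lemma \ref{coding}, the image $\nu$ of $\sigma$ satisfies \eqref{hyp} with $h=\eps/3$. Theorem \ref{balls}, applied with $\eps/4$, gives $\mu_T(B)>0$. This is impossible, since all the chosen orbits miss $B$. So $E_T'$ meets only $O(Te^{\eps T/2})$ of the intervals, which proves the first assertion of Theorem \ref{density}.

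For the second assertion, note that $E_T\subset E'_{\lfloor T\rfloor}$ for large $T$. A point that belongs to $E_T$ for arbitrarily large $T$ therefore belongs to $E_n'$ for infinitely many integers $n$. The series $\sum_ne^{\eps n}(e^{-n})^{2\eps}$ converges, so the set of these points has Hausdorff dimension at most $2\eps$. As $\eps$ is arbitrary, its dimension is zero.

\end{document}
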